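\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
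\newcommand{\Cao}{\mathcal C_{(\mathrm{AO})}}
\newcommand{\Crao}{\mathcal C_{(\mathrm{rAO})}}

\begin{document}

\title[Unique and non-unique prime factorization]{Unique and non-unique prime factorization for full type III factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Unique Prime Factorization (UPF) for tensor products of full factors satisfying the strong condition (AO) relative to an amenable subalgebra. This covers the class $\Cao$ of Houdayer--Isono and all full crossed products of amenable von Neumann algebras by bi-exact groups. We then show that UPF is false for full factors in general: every nonempty finite set of integers $\geq 2$ is the set of lengths of the prime factorizations of some full type ${\rm III_1}$ factor. The examples are built from a holomorphic conformal net, whose central charge obstructs tensor product decompositions.
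\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A factor is \emph{prime} if it is not of type I and is not a tensor product of two non type I factors. Ozawa--Popa \cite{OP03} discovered that a tensor product of ${\rm II_1}$ factors of hyperbolic groups has only one decomposition into prime factors. This Unique Prime Factorization (UPF) theorem was carried over to type III factors by Isono \cite{Is14} and by Houdayer--Isono \cite[Theorems A and B]{HI15a}, who treated the nonamenable factors in a class $\Cao$ containing the free Araki-Woods factors. The centralizer assumption made in \cite{HI15a} on the unknown decomposition was removed in \cite{AHHM18}, and Connes' bicentralizer problem, which was the reason for that assumption, has now been solved \cite{HM26}. UPF is also known for biexact factors \cite{DP23,Is25}, and there are versions for infinite tensor products \cite{Is17,DD25}.

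The natural general setting for these results is that of \emph{full} factors, since central sequences already destroy uniqueness up to unitary conjugacy \cite{Ho15}. Isono--Marrakchi \cite{IM19} showed that a full factor has only countably many tensor product decompositions, and that it may have no prime factorization at all. This leaves the question whether a prime factorization of a full factor is unique when it exists. In this paper, we first extend the UPF theorems of \cite{HI15a} to a larger class of full factors. We then answer the general question in the negative.

Throughout, factors have separable predual. A subfactor $P\subset M$ is a \emph{tensor factor} if $M=P\ovt P^c$, where $P^c=P'\cap M$. Two tensor factors are \emph{stably unitarily conjugate}, written $P\sim Q$, if $P\ovt F_1$ and $Q\ovt F_1$ are unitarily conjugate in $M\ovt F_1\ovt F_2$ for type ${\rm I}_\infty$ factors $F_1,F_2$.

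We denote by $\Crao$ the class of von Neumann algebras that embed with expectation into one satisfying the relative strong condition (AO) of Definition \ref{def-rao}. It contains $\Cao$. It also contains $B\rtimes\Gamma$ for every action of a countable bi-exact group $\Gamma$ on an amenable von Neumann algebra $B$ with separable predual.

\begin{letterthm}\label{thmA}
Let $m\geq1$ and let $M_1,\dots,M_m$ be any full non type ${\rm I}$ factors in the class $\Crao$.
\begin{enumerate}
\item Let $L$ be any full factor, possibly trivial. Every tensor factor of $M_1\ovt\cdots\ovt M_m\ovt L$ is stably unitarily conjugate to $(\overline\bigotimes_{i\in S}M_i)\ovt L_0$ for a unique subset $S\subset\{1,\dots,m\}$ and some tensor factor $L_0$ of $L$.
\item Let $N_1,\dots,N_n$ be any full prime factors and $M_0,N_0$ any amenable factors. Then $M_0\ovt\cdots\ovt M_m$ and $N_0\ovt\cdots\ovt N_n$ are stably isomorphic if and only if $m=n$ and, after permuting $N_1,\dots,N_n$, the factors $M_i$ and $N_i$ are stably isomorphic for all $0\leq i\leq m$.
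\end{enumerate}
\end{letterthm}

Nonamenable factors in $\Cao$ are full \cite{HR14}, so Theorem \ref{thmA} contains \cite[Theorems A and B]{HI15a}. It applies as well to $\rL^\infty(X)\rtimes\Gamma$ for every strongly ergodic free nonsingular action of a bi-exact group on a nonatomic space, as these factors are full \cite[Theorem C]{HI15b}. They need not be solid, and hence need not be biexact: consider $\F_3\curvearrowright[0,1]^{\F_3/\F_2}$. The proof combines an argument of \cite{IM19} with a version of Isono's relative solidity theorem \cite[Theorem E]{Is25} that allows an arbitrary tensor coefficient.

Our main result shows that uniqueness breaks down as soon as the bi-exact group is replaced by $\F_2\times\F_2$. A \emph{zero-sum sequence} is a finite sequence $q=(q_1,\dots,q_n)$ of nonzero integers with sum $0$. For $S\subset\{1,\dots,n\}$, put $q_S=\sum_{j\in S}q_j$. We call $q$ \emph{minimal} if $q_S\neq0$ for every nonempty proper subset $S$. Let $R_\infty$ be the amenable type ${\rm III_1}$ factor.

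\begin{letterthm}\label{thmB}
To every nonempty zero-sum sequence $q=(q_1,\dots,q_n)$, taken up to permutation, one can associate a full type ${\rm III_1}$ factor $M(q)=R_\infty\rtimes(\F_2)^n$ with the following properties, where $M(\emptyset)=\C$.
\begin{enumerate}
\item $M(q)\ovt M(q')\cong M(q\sqcup q')$, where $\sqcup$ denotes concatenation.
\item The tensor factors of $M(q)$, up to stable unitary conjugacy, are in bijection with the subsets $S$ such that $q_S=0$. The tensor factor attached to $S$ is isomorphic to $M(q|_S)$, and its relative commutant is attached to $S^c$.
\end{enumerate}
In particular, $M(q)$ is prime if and only if $q$ is minimal.
\end{letterthm}

Thus $M(1,-1)$ is full and prime, and its tensor square has two prime factorizations that are not stably unitarily conjugate. Uniqueness fails up to abstract isomorphism too. For every $k\geq2$, we have
$$M(k,\underbrace{-1,\dots,-1}_{k})\ovt M(-k,\underbrace{1,\dots,1}_{k})\;\cong\; M(k,-k)\ovt M(1,-1)^{\ovt k},$$
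so a product of $2$ full prime factors can also be a product of $k+1$ of them. In fact, any finite set of lengths can be prescribed.

\begin{letterthm}\label{thmC}
Let $\mathcal L\subset\{2,3,\dots\}$ be any nonempty finite set. There is a full type ${\rm III_1}$ factor which is a tensor product of $r$ prime factors if and only if $r\in\mathcal L$.
\end{letterthm}

We know of no earlier example of a factor with prime factorizations of different lengths. Our obstruction comes from modular theory, and we do not settle whether UPF holds for all full ${\rm II_1}$ factors, or for all solid factors.

Let us describe the proof of Theorem \ref{thmB}. The algebra $N$ of an interval in a holomorphic conformal net behaves as if it were the tensor product of its two ends: there is an automorphism of $N\ovt N$ that exchanges the left ends and fixes the right ends (Lemma \ref{lem-flip}). The modular flow of a suitable weight also splits into a left and a right part. Unlike in a true tensor product, however, each part scales the weight, at the rate $\pm\pi c/12$, where $c$ is the central charge (Proposition \ref{prop-anomaly}). We obtain $M(q)$ by gluing $n$ pieces along copies of $N$, so that the $j$-th piece carries $q_j$ times this anomaly. A free group acts on each piece. This makes $M(q)$ full and forces every tensor factor to consist of whole pieces (Theorem \ref{thm-location}). The anomalies of these pieces must then cancel (Theorem \ref{thm-charge}). The pieces therefore play the role of non-principal prime ideals, with class group $\Z$.

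The idea that a chiral central charge obstructs tensor factorization comes from physics. The number $\pi c/12$ is the thermal energy current discussed in \cite[Appendix D]{Ki05} and \cite{KS19}; see also \cite{HOW21}. Partial permutations of several copies of a system were used by Sopenko \cite{So24} to define an index for invertible phases. Jones--Sopenko--Thorngren \cite{JST26} showed that the $E_8$ net defines a nontrivial class in a Brauer group of quasi-local algebras. We do not use the results of these papers.

\tableofcontents

\section{Preliminaries}

All inclusions are unital. A subalgebra is \emph{with expectation} if it is the range of a faithful normal conditional expectation. We write $J$ for the modular conjugation on $\rL^2(M)$. For any von Neumann subalgebra $N\subset M$, put $\langle M,N\rangle=(JNJ)'$. When $N$ is with expectation, $e_N$ denotes the Jones projection. We refer to \cite{Ta03} for weights and Connes cocycles.

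\subsection*{Tensor factors}

Following \cite{IM19}, for $P,N\subset M$ we write $P\lessdot N$ if there is a conditional expectation from $\langle M,N\rangle$ onto $P$, not necessarily normal. We stress that $N$ need not be with expectation. If $R\subset N'\cap M$ is amenable, then averaging over $\mathcal U(JRJ)$ gives a conditional expectation from $\langle M,N\rangle$ onto $\langle M,N\vee R\rangle$. Hence
\begin{equation}\label{eq-amen}
P\lessdot N\vee R\quad\Longrightarrow\quad P\lessdot N.
\end{equation}
For tensor factors $P,Q$, Popa's intertwining relation $P\preceq Q$ amounts to the existence of a normal conditional expectation from $\langle M,Q\rangle$ onto $P$ (see \cite[Section 2]{IM19}).

\begin{lem}\label{lem-tf}
Let $P,Q$ be any tensor factors of a factor $M$.
\begin{enumerate}
\item We have $P\preceq Q$ if and only if $Q^c\preceq P^c$, if and only if $P\sim Q_0$ for some tensor factor $Q_0$ of $Q$. Moreover, $P\sim Q$ if and only if $P\preceq Q$ and $Q\preceq P$.
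\item $M$ is full if and only if $P$ and $P^c$ are full.
\item If $P$ is full and $P\lessdot Q$, then $P\preceq Q$.
\item Assume that $P\preceq Q$, that $P$ is diffuse and infinite, and that $P^c,Q,Q^c$ are of type ${\rm III}$. Then $uPu^*\subset Q$ for some $u\in\mathcal U(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), see \cite[Section 3]{IM19}, and for (2), see \cite{HMV16}. Item (3) comes from \cite[Lemma 5.2]{IM19}, and we recall the argument. The $P$-bimodule $\rL^2\langle M,Q\rangle$ weakly contains $\rL^2(P)$ by \cite[Appendix]{BMO19}. Since $Q^c$ is a factor, it is weakly contained in $\rL^2(M)$, which is a multiple of $\rL^2(P)$. Over a full factor, a bimodule weakly equivalent to the trivial one contains it \cite[Proposition 3.2]{BMO19}. Thus $P\preceq Q$.

(4) By \cite[Lemma 4.13]{HI15a}, there is a nonzero partial isometry $v$ with $v^*v\in P$, $vv^*\in Q$ and $vPv^*\subset Q$. As $Q$ is of type III, we may take $vv^*=1$. Choose partial isometries $(w_i)_{i\geq1}$ in $P$ with $w_iw_i^*=v^*v$ and $\sum w_i^*w_i=1$, and isometries $(s_i)_{i\geq1}$ in $Q$ with $\sum s_is_i^*=1$. Then $u=\sum s_ivw_i$ works.
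\end{proof}

\begin{lem}\label{lem-conj}
Let $P,R,X$ be any factors and $\iota_1,\iota_2:P\to R$ normal embeddings whose relative commutants are factors. Assume that both relative commutants are infinite, or that one is of type ${\rm III}$. If a nonzero element of $R\ovt X$ intertwines $\iota_1\otimes1$ and $\iota_2\otimes1$, then $\iota_1$ and $\iota_2$ are conjugate by a unitary of $R$.
\end{lem}

\begin{proof}
Slicing gives a nonzero intertwiner in $R$. So the relative commutant of $\iota_1\oplus\iota_2$ in $\mathbf M_2(R)$ is a factor. In this factor $e_{11}$ and $e_{22}$ are infinite, hence equivalent.
\end{proof}

\subsection*{A relative version of the strong condition (AO)}

\begin{df}\label{def-rao}
Let $\cM$ be any von Neumann algebra with separable predual, $H=\rL^2(\cM)$, and $R\subset\cM$ a von Neumann subalgebra. A pair of C$^*$-algebras $(A,\cC)$ with $R\subset A\subset\cM$ and $A\subset\cC\subset\B(H)$ is \emph{nuclear over} $R$ if
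\begin{itemize}
\item $\cC$ is the norm closed linear span of $(R'\cap\cC)A$, and
\item $\pi(\cC)'$ is injective for every unital representation $\pi$ of $\cC$ that is normal on $R$.
\end{itemize}
We say that $\cM$ satisfies the \emph{relative strong condition} (AO) if there are an amenable subalgebra with expectation $B\subset\cM$ and a pair $(A,\cC)$, nuclear over $B$, such that $A$ is $\sigma$-weakly dense in $\cM$ and $[\cC,JAJ]$ lies in the norm closed linear span of $\cM e_B\B(H)$.
\end{df}

For $B=\C$, this is the strong condition (AO) of \cite{HI15a}. Hence $\Cao\subset\Crao$. The case $n=1$, $S=\{1\}$, $R=B$ of the next lemma gives the crossed products mentioned in the introduction.

Let $G=\Gamma_1\times\dots\times\Gamma_n$ be a product of bi-exact groups acting on $B$, and let $M=B\rtimes G$, with canonical unitaries $u_g$. For $S\subset\{1,\dots,n\}$, put
$$G_S=\prod_{j\in S}\Gamma_j\qquad\text{and}\qquad B_j=B\rtimes G_{\{j\}^c}.$$
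The algebra $\ell^\infty(G)$ acts diagonally on $H=\bigoplus_g u_g\rL^2(B)$ and commutes with $B$ and $JBJ$. Let $\cS_j\subset\ell^\infty(\Gamma_j)\subset\ell^\infty(G)$ consist of the functions that are invariant under right translations modulo $c_0(\Gamma_j)$. By bi-exactness, the left translation action $\Gamma_j\curvearrowright\cS_j$ is amenable \cite[Section 15.2]{BO08}.

\begin{lem}\label{lem-crossed}
Let $S\subset\{1,\dots,n\}$ and let $R\subset B$ be any $G_S$-invariant amenable von Neumann subalgebra. Put $\cS={\rm C}^*(\cS_j:j\in S)$, $A={\rm C}^*(R,u_g:g\in G_S)$ and $\cC={\rm C}^*(\cS,A)$. Then $(A,\cC)$ is nuclear over $R$, the algebra $\cS$ commutes with $B\rtimes G_{S^c}$, and $[\cC,J(B\rtimes_{\rm alg}G)J]$ lies in the closed linear span of $\bigcup_{j\in S}Me_{B_j}\B(H)$.
\end{lem}

\begin{proof}
The second assertion is clear, and $\cC$ is the closed span of $\cS A$. Let $\pi$ be normal on $R$. Averaging $\pi(R)'$ over the abelian group $\mathcal U(\pi(\cS))$ shows that $Y=\pi(R\cup\cS)'$ is injective. Since $G_S\curvearrowright\cS$ is amenable, there are finitely supported maps $m_k:G_S\to\cS_+$ with $\sum_gm_k(g)=1$ and $\|\sum_g|s\cdot m_k(g)-m_k(sg)|\|\to0$ for all $s\in G_S$. As $\pi(\cS)$ is central in $Y$, any cluster point of the maps $T\mapsto\sum_g\pi(m_k(g)u_g)T\pi(u_g)^*$ is a conditional expectation from $Y$ onto $\pi(\cC)'$. So $\pi(\cC)'$ is injective.

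The closed span $\mathcal K_j$ of $c_0(\Gamma_j)\B(H)$ is contained in that of $Me_{B_j}\B(H)$. It is stable under left multiplication by $\cC$ and by $J(B\rtimes_{\rm alg}G)J$. The only nonzero commutators of generators are the $[f,Ju_gJ]$ with $f\in\cS_j$, and these lie in $\mathcal K_j$. The last assertion follows from the Leibniz rule.
\end{proof}

\subsection*{Holomorphic conformal nets}

We fix a nontrivial diffeomorphism covariant conformal net $\cA$ on the circle that is completely rational with $\mu$-index $1$ in the sense of \cite{KLM99}. One may take the $E_8$ lattice net \cite[Corollary 3.19]{DX04} or the moonshine net \cite[Example 3.8]{KL04}. Let $\Omega$ be the vacuum vector. Intervals are open, nonempty and non-dense, and $K'$ is the interior of the complement of $K$. We only use the following standard properties; see \cite{KLM99}, \cite[Sections 2 and 4]{CW04} and \cite[Sections 3 and 5]{FH04}.

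\begin{itemize}
\item[(C1)] The $\cA(K)$ form an increasing family of amenable type ${\rm III_1}$ factors on a separable Hilbert space, and $\Omega$ is cyclic and separating for each of them. We have $\cA(K)'=\cA(K')$. If $K_1,K_2$ arise by removing a point from $K$, then $\cA(K)=\cA(K_1)\vee\cA(K_2)$.
\item[(C2)] If $\overline K\subset L$, there is a type I factor between $\cA(K)$ and $\cA(L)$. If four points cut the circle into consecutive intervals $K_1,\dots,K_4$, then $\cA(K_1)\vee\cA(K_3)$ is naturally isomorphic to $\cA(K_1)\ovt\cA(K_3)$, and its commutant is $\cA(K_2)\vee\cA(K_4)$.
\item[(C3)] There is a projective unitary representation $U$ of ${\rm Diff}_+(S^1)$ such that $\Ad U(\gamma)$ maps $\cA(K)$ onto $\cA(\gamma K)$ by an isomorphism depending only on $\gamma|_K$.
\item[(C4)] The flow of a smooth real vector field $f$ is represented by $e^{\ri tT(f)}$. The self-adjoint operators $T(f)$ depend linearly on $f$ on a common $U$-invariant domain containing $\Omega$, and $\langle T(f)\Omega,\Omega\rangle=0$.
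\item[(C5)] Let $y$ be the Cayley coordinate and $I=\{0<y<\infty\}$. The modular unitaries of $(\cA(I),\Omega)$ are $e^{\ri tT(k)}$, where $k=\lambda y\partial_y$ and $|\lambda|=2\pi$. If $\gamma(I)=I$ and $h=h(y)\partial_y$ has compact support in $I$, then
$$\langle U(\gamma)T(h)U(\gamma)^*\Omega,\Omega\rangle=-\frac{c}{24\pi}\int\{\gamma,y\}\,h(y)\,dy.$$
Here $\{\gamma,y\}$ is the Schwarzian derivative and $c>0$ is the central charge.
\end{itemize}

\section{Locating commuting subalgebras}

In this section, $\cM$ is any von Neumann algebra with separable predual and $H=\rL^2(\cM)$. We fix a subfactor with expectation $P\subset\cM$ and von Neumann subalgebras with expectation $B_1,\dots,B_n\subset\cM$.

We use Marrakchi's theorem \cite{Ma19}: for any inclusion with expectation $P\subset X$, some pointwise $\sigma$-weak limit of convex combinations of the maps $\Ad(u)$, $u\in\mathcal U(P)$, sends $X$ into $P'\cap X$. The next lemma is a variant of \cite[Theorem C]{Is25}.

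\begin{lem}\label{lem-average}
There are a subset $S\subset\{1,\dots,n\}$ and a unital completely positive (ucp) map $\Psi:\B(H)\to\B(H)$ with the following properties.
\begin{enumerate}
\item $\Psi$ is the identity on $P'$ and is normal on $\cM$.
\item For $j\in S$, we have $\Psi(e_{B_j})=0$.
\item For $j\notin S$, there is a nonzero bounded $P$-$\cM$-bimodular map from $H$ into a fusion product $H\otimes_{B_j}\dots\otimes_{B_j}H$ with at least two terms.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cD(H)$ be the pointwise $\sigma$-weak closure of the maps $T\mapsto\sum_ka_k^*Ta_k$ on $\B(H)$, where $(a_k)$ is a sequence in $P$ with $\sum a_k^*a_k=1$. It is a compact convex semigroup of $P'$-bimodular ucp maps preserving $\cM$.

The states $\mu$ on $P$ such that $\mu(\cdot)1$ extends to an element of $\cD(H)$ form a weak$^*$ closed convex set. This set is nonempty, by the theorem above with $X=P$. Let $x=x^*\in P$ and $\varepsilon>0$. Since $P$ is a factor, we can choose the $a_k$ to be partial isometries with ranges under the spectral projection of $x$ for $[\max{\rm sp}(x)-\varepsilon,\infty)$. Composing, we find a state in our set with $\mu(x)\geq\max{\rm sp}(x)-\varepsilon$. By the Hahn--Banach theorem, the set contains all states.

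Fix $\Phi_0\in\cD(H)$ whose restriction to $P$ is a faithful normal state $\mu$. All elements of $\cD(H)$ commute on $\cM$ with the expectation $\rE_P$. So for every $\Phi\in\cD(H)$, the map $\Phi\Phi_0$ preserves $\mu\circ\rE_P$ and is therefore normal on $\cM$.

Fix $j$ and consider the amalgamated free product $X=\cM*_{B_j}(B_j\otimes\C^2)$, where $\C^2$ carries the uniform trace \cite{Ue98}. Let $\rE:X\to\cM$ be the canonical expectation and $e$ its Jones projection. Put $f=1\otimes(1,-1)$. Then $\rE(f)=0$ and $\rE(fxf)=\rE_{B_j}(x)$ for $x\in\cM$, so that
$$e_{B_j}=e\,f\,JfJ\,e.$$
By the decomposition into reduced words, $\rL^2(X)\ominus H$ is a direct sum of $\cM$-subbimodules of the fusion products in (3).

Let $S$ be the set of those $j$ for which $P'\cap X\subset\cM$. If $j\notin S$, there is a nonzero $y\in P'\cap X$ with $\rE(y)=0$, and the map $\eta\mapsto y\eta$ gives (3). If $j\in S$, choose $\Psi_j\in\cD(\rL^2(X))$ with $\Psi_j(X)\subset\cM$. For every $\Phi\in\cD(\rL^2(X))$, we have
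$$\Psi_j\Phi(f)=\rE(\Psi_j\Phi(f))=\Psi_j\Phi(\rE(f))=0.$$
As $e$ and $JfJ$ commute with $P$, we get $\Psi_j\Phi(e_{B_j})=0$. By compactness, restriction to the corner $\B(H)$ maps $\cD(\rL^2(X))$ onto $\cD(H)$. So we may regard $\Psi_j$ as an element of $\cD(H)$ with $\Psi_j\Phi(e_{B_j})=0$ for all $\Phi\in\cD(H)$. Take $\Psi=(\prod_{j\in S}\Psi_j)\Phi_0$, in any order.
\end{proof}

Observe that for any subalgebra $D\subset\cM$ and any $D$-$\cM$-bimodule $K$,
\begin{equation}\label{eq-map}
\text{a nonzero bounded $P$-$\cM$-bimodular map }V:H\to H\otimes_DK\text{ yields }P\lessdot D.
\end{equation}
Indeed, $T\mapsto\rE_P(V^*(T\otimes1)V)$ is a nonzero multiple of a conditional expectation from $\langle\cM,D\rangle$ onto $P$. For the indices in $S$, we adapt Ozawa's argument \cite{Oz03}.

\begin{prop}\label{prop-ao}
Let $S$ be as in Lemma \ref{lem-average} and let $Q\subset\cM$ be any subalgebra with expectation that commutes with $P$. Let $N\subset\cM$ be any von Neumann subalgebra and $(A,\cC)$ a pair that is nuclear over some $R$, with $\cC\subset N'$ and $A\vee N=\cM$. Assume that $[\cC,JxJ]$ lies in the closed linear span of $\bigcup_{j\in S}\cM e_{B_j}\B(H)$ for all $x$ in a $\sigma$-weakly dense $*$-subalgebra of $\cM$. Then $Q\lessdot N$.
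\end{prop}

\begin{proof}
By the Cauchy--Schwarz inequality, $\Psi$ vanishes on $J\cM Je_{B_j}\B(H)$ for $j\in S$. So for $T\in J\cC J$, we have $\Psi(Tx)=\Psi(xT)$ for all $x$ in the dense subalgebra. Since $\Psi|_\cM$ is normal, the Cauchy--Schwarz inequality and Kaplansky's theorem extend this identity to all $x\in\cM$. Therefore $\Psi(J\cC J)$ commutes with $Q$. It also commutes with $JNJ$.

Let $(\pi,V)$ be the minimal Stinespring dilation of $\Psi|_{J\cC J}$. We have $\pi(a)V=Va$ for $a\in JAJ$. So the space of $\pi$ is spanned by $\pi(J(R'\cap\cC)J)VH$, which shows that $\pi$ is normal on $JRJ$. Hence $\pi(J\cC J)'$ is injective.

The formula $\tau(y)\pi(T)V\eta=\pi(T)Vy\eta$ defines a unital $*$-homomorphism $\tau:\Psi(J\cC J)'\to\pi(J\cC J)'$. Extend it to a ucp map $\widetilde\tau:\B(H)\to\pi(J\cC J)'$ and put $\Theta=V^*\widetilde\tau(\cdot)V$. Then $\Theta$ is the identity on $Q$ and on $JNJ$, and its range commutes with $JAJ$. So $\Theta$ maps $(JNJ)'$ into $(JAJ\cup JNJ)'=\cM$, and $\rE_Q\circ\Theta$ is the required expectation.
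\end{proof}

\section{The two ends of a holomorphic conformal net}

Put $N=\cA(I)$ and $\varphi=\langle\,\cdot\,\Omega,\Omega\rangle$. From now on, we identify $I$ with $\R$ through the coordinate $x$ given by $y=e^{\lambda x}$. Thus $k=\partial_x$ on $I$, and $\cA(a,b)\subset N$ is defined for $-\infty\leq a<b\leq\infty$.

The first lemma is the soliton construction of Longo--Xu \cite{LX03} in the case of $\mu$-index $1$.

\begin{lem}\label{lem-flip}
Let $a<b$ be any real numbers. There is an automorphism $\theta$ of $N\ovt N$ that is the flip on $\cA(-\infty,a)^{\ovt2}$, is the identity on $\cA(b,\infty)^{\ovt2}$, and globally preserves $\cA(a,b)^{\ovt2}$.
\end{lem}

\begin{proof}
Let $p(z)=z^2$ be the double cover of the circle. For an interval $L$, let $\cA(p^{-1}L)$ be generated by the algebras of the two components of $p^{-1}L$. By (C2) and (C3), an ordering of the two sections of $p$ over $L$ gives an isomorphism $\iota_L:\cA(L)^{\ovt2}\to\cA(p^{-1}L)$.

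Put $K=(a,b)$. The intervals $I$ and $K'$ cover the circle and intersect in $(-\infty,a)\cup(b,\infty)$. Order the sections over $I$ and over $K'$ so that they agree over $(b,\infty)$. Since the cover is connected, they are exchanged over $(-\infty,a)$.

Being an isomorphism of type III factors on separable Hilbert spaces, $\iota_{K'}$ is implemented by a unitary $V$. As $I'\subset K'$, the map $\Ad(V)$ sends $\cA(I')^{\ovt2}$ onto $\cA(p^{-1}I')$. Taking commutants and using (C2), we see that it sends $N\ovt N$ onto $\cA(p^{-1}I)$. Then $\theta=\iota_I^{-1}\circ\Ad(V)$ has the first two properties. The third follows by taking relative commutants, using (C1).
\end{proof}

Composing with the flip exchanges the roles of the two half-lines in Lemma \ref{lem-flip}. The next result is the source of our obstruction.

\begin{prop}\label{prop-anomaly}
There are a faithful normal semifinite weight $\psi$ on $N$, commuting flows $\alpha^+,\alpha^-$ on $N$ and a real number $\kappa\neq0$ such that $\alpha^+$ fixes $\cA(-\infty,1)$ pointwise, $\alpha^-$ fixes $\cA(-1,\infty)$ pointwise, and
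$$\sigma_t^\psi=\alpha^+_t\alpha^-_t,\qquad\psi\circ\alpha_s^\pm=e^{\pm\kappa s}\psi\qquad(s,t\in\R).$$
\end{prop}

\begin{proof}
Choose a smooth real function $\chi$ supported in $(1,\infty)$ and equal to $1$ near $+\infty$. The vector fields $\chi(\pm x)\partial_x$ on $I$ extend to smooth vector fields $\ell_\pm$ on the circle. Put $\alpha_s^\pm=\Ad(e^{\ri sT(\ell_\pm)})|_N$. By (C3), these flows commute and fix the stated subalgebras.

Let $h$ be equal to $\ell_++\ell_--k$ on $I$ and to $0$ elsewhere. It has compact support in $I$. The unitary $v_t=e^{\ri tT(k+h)}e^{-\ri tT(k)}$ represents a diffeomorphism that is the identity on $I'$, so $v_t\in N$. As $(v_t)$ is a $\sigma^\varphi$-cocycle, there is a weight $\psi$ with $[D\psi:D\varphi]_t=v_t$. By (C3), we have $\sigma_t^\psi=\alpha_t^+\alpha_t^-$.

Since $\alpha_s^+$ commutes with $\sigma^\psi$ and $N$ is a factor, $\alpha_s^+$ scales $\psi$. The scaling factor is multiplicative and measurable in $s$. Hence $\psi\circ\alpha_s^+=e^{\kappa s}\psi$ for some $\kappa\in\R$, and then $\psi\circ\alpha_s^-=e^{-\kappa s}\psi$. It remains to compute $\kappa$.

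Put $V_s=e^{\ri sT(\ell_+)}$, $\varphi_s=\varphi\circ\alpha^+_{-s}$ and $r(s)=\langle V_sT(h)V_s^*\Omega,\Omega\rangle$. We have
$$\alpha_s^+(v_t)=[D(\psi\circ\alpha^+_{-s}):D\varphi_s]_t=e^{-\ri\kappa st}\,v_t\,[D\varphi:D\varphi_s]_t.$$
So the relative modular operator $\Delta_s$ of $(\varphi_s,\varphi)$ satisfies
$$\Delta_s^{\ri t}\Omega=[D\varphi_s:D\varphi]_t\,\Omega=e^{-\ri\kappa st}\,V_sv_t^*V_s^*\,v_t\Omega.$$
For $\eta$ in the domain of (C4), the maps $t\mapsto v_t\eta$ and $t\mapsto v_t^*\eta$ have norm derivatives $\ri T(h)\eta$ and $-\ri T(h)\eta$ at $t=0$. By Stone's theorem, $\Omega$ lies in the domain of $\log\Delta_s$, and
$$\langle(\log\Delta_s)\Omega,\Omega\rangle=-\kappa s-r(s).$$
Since $\|\Delta_s^{1/2}\Omega\|^2=\varphi_s(1)=1$, Jensen's inequality gives $\kappa s+r(s)\geq0$ for all $s\in\R$. By (C5), the function $r$ is smooth and $r(0)=0$. Therefore
$$\kappa=-r'(0)=\frac{c}{24\pi}\int\ell_+'''(y)\,h(y)\,dy.$$
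In the coordinate $y$, we have $\ell_+(y)=\lambda y\chi(x)$ and $\ell_+'''(y)=(\lambda y)^{-2}(\chi'''-\lambda^2\chi')(x)$. On the support of this function, $h(y)=\lambda y(\chi(x)-1)$. Since $\int\chi'''(\chi-1)\,dx=-\int\chi''\chi'\,dx=0$ and $\int\chi'(\chi-1)\,dx=-\frac12$, we obtain
\[|\kappa|=\frac{c}{24\pi}\cdot\frac{\lambda^2}{2}=\frac{\pi c}{12}\neq0.\qedhere\]
\end{proof}

\section{The factors $M(q)$}

\subsection*{Construction}

Let $q=(q_1,\dots,q_n)$ be any nonempty zero-sum sequence. Let $\Gamma_j$ be a copy of $\F_2$ and put $G=\prod_j\Gamma_j$ and $\Lambda_j=\Gamma_j\times\{1,\dots,|q_j|\}$. The elements $(e,l)\in\Lambda_j$ are called \emph{roots}, positive or negative according to the sign of $q_j$.

Since $\sum q_j=0$, we can choose a bijection between the positive and the negative roots, which we call a \emph{wiring}. Let $W$ be obtained from $\bigsqcup_j\Lambda_j$ by identifying matched roots. We regard each $\Lambda_j$ as a subset of $W$ and put
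$$(B,\varphi_B)=\overline{\bigotimes_{w\in W}}(N,\varphi),$$
so that $B\cong R_\infty$.

Put $I_j=(1,\infty)$ if $q_j>0$ and $I_j=(-\infty,-1)$ if $q_j<0$. Let $R_j\subset B$ be generated by the copies of $\cA(I_j)$ at the roots of $\Lambda_j$ and the copies of $N$ at the other points of $\Lambda_j$. Let $Z$ be generated by the copies of $\cA(-1,1)$ at all roots. By (C1), the amenable factors $Z,R_1,\dots,R_n$ commute and generate $B$, and
\begin{equation}\label{eq-dual}
R_j=\Big(Z\vee\bigvee_{i\neq j}R_i\Big)'\cap B.
\end{equation}
We say that an automorphism of $B$ is \emph{supported at} $j$ if it fixes pointwise $Z$ and all $R_i$ with $i\neq j$. By \eqref{eq-dual}, it then preserves $R_j$. So automorphisms supported at different indices commute.

Using Lemma \ref{lem-flip}, fix two automorphisms $\theta_\pm$ of $N\ovt N$. We take $\theta_+$ to be the identity over $(2,\infty)$ and the flip over $(-\infty,1)$, and $\theta_-$ to be the identity over $(-\infty,-2)$ and the flip over $(-1,\infty)$.

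For each of the two free generators $s$ of $\Gamma_j$, define $\rho_s\in{\rm Aut}(B)$ in two steps. First permute the tensor positions in $\Lambda_j$ by $(g,l)\mapsto(sg,l)$. Then apply $\theta_{{\rm sign}(q_j)}$ to each pair of positions $(e,l),(s,l)$. The part of a root lying outside $I_j$ is moved by the first step and moved back by the second. Thus $\rho_s$ is supported at $j$. As the $\Gamma_j$ are free, we obtain an action $\rho:G\curvearrowright B$. Put
$$M=M(q)=B\rtimes_\rho G,\qquad R_S=\bigvee_{j\in S}R_j,\qquad M_S=R_S\vee\{u_g:g\in G_S\}''.$$
The subalgebras $M_S$, $Z$ and $M_{S^c}$ commute and generate $M$.

Let $X=W\times\{+,-\}$. For $\xi=(w,\pm)\in X$, let $\cA_\xi$ be the copy of $\cA(2,\infty)$, respectively of $\cA(-\infty,-2)$, at position $w$. The action $\rho$ permutes these algebras, which defines an action $G\curvearrowright X$.

\begin{lem}\label{lem-tree}
For every finite subset $F\subset X$, there is $g\in G$ such that $gF\cap F=\emptyset$.
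\end{lem}

\begin{proof}
Let $\epsilon$ be the sign of $q_j$. Let $X_j$ consist of the pairs $(w,\epsilon)$ with $w\in\Lambda_j$ and the pairs $(w,-\epsilon)$ with $w\in\Lambda_j$ not a root. Then $X=\bigsqcup_jX_j$, and $\Gamma_j$ acts trivially outside $X_j$. It suffices to show that $\Gamma_j$ acts freely on $X_j$.

On pairs of the first kind, it acts by left translation. On pairs of the second kind, a generator $s$ acts on $\Gamma_j\setminus\{e\}$ by $g\mapsto sg$ for $g\neq s^{-1}$ and by $s^{-1}\mapsto s$. As in \cite{JV84}, identify $g\neq e$ with the edge of the Cayley tree that leaves $g$ towards $e$. The action becomes left translation on the edges, which is free.
\end{proof}

\subsection*{Modular flows and change of wiring}

Let $\psi_B$ be the tensor product of the weight $\psi$ at the finitely many roots and of the state $\varphi$ at all other positions. Let $\widehat\psi=\psi_B\circ\rE_B$ be the dual weight on $M$.

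\begin{prop}\label{prop-structure}
There are commuting flows $\alpha^1,\dots,\alpha^n$ on $M$ such that
$$\sigma_t^{\widehat\psi}=\alpha_t^1\cdots\alpha_t^n\qquad\text{and}\qquad\widehat\psi\circ\alpha_t^j=e^{\kappa q_jt}\,\widehat\psi.$$
Up to isomorphism, $M$ does not depend on the wiring. If $q_S=0$, there is a decomposition $M=P_S\ovt P_{S^c}$ such that, for $T\in\{S,S^c\}$,
\begin{enumerate}
\item $P_T=(B\cap P_T)\rtimes G_T\cong M(q|_T)$ and $B\cap P_T$ is a factor;
\item $M_T\subset P_T$, and $\alpha^j$ fixes $P_T$ pointwise for $j\notin T$.
\end{enumerate}
\end{prop}

\begin{proof}
On $B$, let $\alpha^j$ act as $\alpha^{{\rm sign}(q_j)}$ at the roots of $\Lambda_j$, as $\sigma^\varphi$ at the other points of $\Lambda_j$, and trivially elsewhere. Then $\alpha^j_t$ is supported at $j$. By Proposition \ref{prop-anomaly}, we have $\sigma_t^{\psi_B}=\prod_j\alpha_t^j$ and $\psi_B\circ\alpha_t^j=e^{\kappa q_jt}\psi_B$.

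For $g\in\Gamma_j$, write $\sigma_t^{\widehat\psi}(u_g)=z_t(g)u_g$ with $z_t(g)\in\mathcal U(B)$. Then
$$\Ad(z_t(g))\rho_g=\sigma_t^{\psi_B}\rho_g\sigma_{-t}^{\psi_B}=\alpha_t^j\rho_g\alpha_{-t}^j.$$
So $\Ad(z_t(g))$ is supported at $j$, and $z_t(g)\in R_j$ by \eqref{eq-dual}. It follows that $g\mapsto z_t(g_j)$ is a $\rho$-cocycle on $G$, and that $\alpha_t^j\rho_g\alpha_{-t}^j=\Ad(z_t(g_j))\rho_g$ for all $g\in G$. Hence $\alpha_t^j$ extends to $M$ by $u_g\mapsto z_t(g_j)u_g$. The extension commutes with $\rE_B$. It agrees with $\sigma_t^{\widehat\psi}$ on $M_{\{j\}}$ and is the identity on $Z$ and $M_{\{j\}^c}$. The first assertion follows.

Any two wirings differ by finitely many transpositions of negative roots. For one such transposition, apply the automorphism of Lemma \ref{lem-flip} with $(a,b)=(-1,1)$ to the two positions concerned. It preserves $Z$ and carries each $R_j$ of the old wiring onto the $R_j$ of the new one, respecting the labels in $\Lambda_j$. The restrictions of $\rho|_{\Gamma_j}$ and $\alpha^j$ to $R_j$ do not involve the wiring. So our automorphism intertwines the actions $\rho$ and the flows $\alpha^j$ on $B$, and hence matches the weights $\psi_B$ up to a scalar. It therefore extends to an isomorphism of the crossed products that respects $B$, the $u_g$, the $M_T$, the modular flow and the flows $\alpha^j$.

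If $q_S=0$, we may thus assume that the wiring matches the roots of $\bigsqcup_{j\in S}\Lambda_j$ among themselves. The whole construction then splits as a tensor product, and (1) and (2) are clear.
\end{proof}

\subsection*{Fullness}

The first step below is the inner amenability argument of \cite{Ef73}. The probability measures in the second step are modeled on those used for wreath products in \cite{Oz04}.

\begin{prop}\label{prop-full}
$M(q)$ is a full factor of type ${\rm III_1}$.
\end{prop}

\begin{proof}
Let $(x_k)$ be a bounded sequence in $M$ such that $\varphi_B(\rE_B(x_k))=0$ and $[x_k,x]\to0$ strongly for all $x\in M$. Let $\omega$ be any nonprincipal ultrafilter and $\xi_0\in\rL^2(B)$ the vector of $\varphi_B$. The formula $\iota(\eta)=(x_k\eta)^\omega$ defines a bounded $M$-bimodular map from $\rL^2(M)$ into its Hilbert space ultrapower. To prove that $M$ is a full factor, it suffices to show that $\iota(\xi_0)=0$.

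\emph{Step 1: reduction to $B$.} For $f\in\ell^\infty(G)$, the operator $e_B\iota^*f\iota e_B$ on $\rL^2(B)$ commutes with $B$ and $JBJ$, so it is a scalar $m(f)$. Conjugating by $u_gJu_gJ$ shows that the positive functional $m$ is conjugation invariant. As $\F_2$ is not inner amenable, $m$ vanishes on each set $\{g:g_j\neq e\}$. Hence $\iota(\eta)=(y_k\eta)^\omega$ for $\eta\in\rL^2(B)$, where $y_k=\rE_B(x_k)$. Note that $[y_k,b]\to0$ and $\rho_g(y_k)-y_k\to0$ strongly for $b\in B$ and $g\in G$. From now on, we restrict $\iota$ to $\rL^2(B)$.

\emph{Step 2: reduction to finitely many positions.} For a finite set $F\subset W$, let $p_F$ be the projection of $\rL^2(B)$ onto $\bigotimes_{w\in F}(\rL^2(N)\ominus\C\Omega)$, and put $e_F=\sum_{F'\subset F}p_{F'}$. On the ultrapower of $\rL^2(B)$, put $z=1-\sup_Fe_F$. We show that $z\iota=0$.

Let $|w|$ be the word length of the group coordinate of $w\in W$. Let $\mu_F$ be the probability measure on $F$ proportional to $1+|w|$, and let $\mu_\emptyset$ be any probability measure on $W$. As $F$ tends to infinity in the set of finite subsets of $W$, the average of $|w|$ over $F$ tends to infinity. It follows that
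$$\|\mu_F-\mu_{F\setminus F_0}\|_1\to0\qquad\text{and}\qquad\|s\mu_F-\mu_{sF}\|_1\to0.$$
Here $F_0$ is any fixed finite set, and $s\in\Gamma_j$ acts on $W$ by translation on $\Lambda_j$ and trivially elsewhere.

For $f\in\ell^\infty(W)$, put $\Theta(f)=\sum_F\mu_F(f)p_F$. An operator acting on finitely many tensor positions commutes with $z$. By the first limit, it also commutes with $\Theta(f)z$. So $\iota^*\Theta(f)z\iota$ commutes with $B$ and $JBJ$, and is a scalar $m'(f)$.

For a generator $s$ of $\Gamma_j$, the automorphism $\rho_s$ is implemented by the product $U_s$ of the permutation unitary of $s$ and a unitary acting on finitely many positions. The unitary $U_s$ commutes with $z$ and $\iota$, and the two limits give $U_s\Theta(f)U_s^*z=\Theta(s\cdot f)z$. So the positive functional $m'$ is $\Gamma_j$-invariant, and $m'(1_{\Lambda_j})=0$ by nonamenability. Thus $m'(1)=0$, that is, $z\iota=0$.

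\emph{Step 3: conclusion.} Let $\varepsilon>0$ and choose $F$ with $\|(1-e_F)\iota(\xi_0)\|\leq\varepsilon$. Let $\rE_F$ be the $\varphi_B$-preserving expectation onto $N^{\ovt F}$. By (C2), there is a type I factor between $\cA(-2,2)^{\ovt F}$ and $N^{\ovt F}$. Let $(e_{ij})$ be a system of matrix units for it and put
$$y_k'=\sum_ie_{i1}\rE_F(y_k)e_{1i}.$$
Since $[\rE_F(y_k),e_{i1}]\to0$ strongly, we have $y_k'-\rE_F(y_k)\to0$ strongly. Moreover, $y_k'$ commutes with $\cA(-2,2)^{\ovt F}$. By (C2) again, $y'_k$ lies in the algebra generated by the $\cA_\xi$ with $\xi\in F\times\{\pm\}$.

By Lemma \ref{lem-tree}, there is $g\in G$ such that all $\rho_g(y_k')$ are supported on $W\setminus F$. Since $\varphi_B(y_k)=0$, the vector $\zeta=(\rho_g(y_k')\xi_0)^\omega$ is orthogonal to $e_F\iota(\xi_0)$.

The sequence $d_k=y_k-y_k'$ asymptotically commutes with a $\sigma$-weakly dense $*$-subalgebra of $B$. So the weak limit of $d_k^*d_k$ along $\omega$ is a scalar, which is at most $\varepsilon^2$. Applying the normal state $\varphi_B\circ\rho_g$, we get $\|\iota(\xi_0)-\zeta\|\leq\varepsilon$. Thus $\iota(\xi_0)$ is within $\varepsilon$ of each of two orthogonal vectors, so $\|\iota(\xi_0)\|\leq2\varepsilon$. This proves that $M$ is a full factor.

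Since $B\subset M$ is with expectation, $M$ is of type III. Being full, it is not of type ${\rm III_0}$ \cite{Co74}. Suppose that $\sigma_t^{\widehat\psi}$ is inner. Taking a nonzero Fourier coefficient, we see that $\sigma_t^{\psi_B}$ equals some $\rho_g$ modulo an inner automorphism of $B$. So $\rho_g$ acts trivially on centralizing sequences.

Choose unitaries $v_k\in N$ with $\varphi(v_k)=0$ and $\|v_k\varphi-\varphi v_k\|\to0$, and place them at distinct positions in $\Lambda_j$. This is a centralizing sequence in $B$, and $\rho_g$ moves it if $g_j\neq e$. Hence $g=e$, and $t=0$ because $B\cong R_\infty$. This rules out type ${\rm III}_\lambda$ for $0<\lambda<1$.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}}

\subsection*{Two key intermediate results}

\begin{thm}\label{thm-location}
Let $M=M(q)=P\ovt Q$ be any tensor product decomposition. There is a subset $S\subset\{1,\dots,n\}$ such that $P\lessdot M_S$ and $Q\lessdot M_{S^c}$.
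\end{thm}

\begin{proof}
Let $S$ be given by Lemma \ref{lem-average} for $P$ and the subalgebras $B_j=B\rtimes G_{\{j\}^c}$. Let $(A,\cC)$ be the pair given by Lemma \ref{lem-crossed} for $R=Z\vee R_S$. Then $\cC$ commutes with $M_{S^c}$ and $A\vee M_{S^c}=M$. Proposition \ref{prop-ao} yields $Q\lessdot M_{S^c}$.

Put $H=\rL^2(M)$ and $K_T=H\otimes_{B\rtimes G_T}H$. Let $j\notin S$. Since $M=B_j\rtimes\Gamma_j$, the fusion products in Lemma \ref{lem-average}(3) are multiples of $K_{\{j\}^c}$. The commutant of the $P$-$M$-bimodule $H$ is the factor $Q$. So $H$ embeds, as a $P$-$M$-bimodule, into a multiple of $K_{\{j\}^c}$.

Suppose that $H$ also embeds into a multiple of $K_T$, where $j\in T$. Then $K_{\{j\}^c}=H\otimes_MK_{\{j\}^c}$, and hence $H$, embeds into a multiple of
$$K_T\otimes_MK_{\{j\}^c}\cong K_{T\setminus\{j\}}.$$
This isomorphism holds because $H\cong\rL^2(B\rtimes G_T)\otimes_{B\rtimes G_{T\setminus\{j\}}}\rL^2(B_j)$. By induction, $H$ embeds into a multiple of $K_S$. By \eqref{eq-map}, we get $P\lessdot B\rtimes G_S=M_S\vee Z\vee R_{S^c}$. The algebra $Z\vee R_{S^c}$ is amenable and commutes with $M_S$, so $P\lessdot M_S$ by \eqref{eq-amen}.
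\end{proof}

\begin{thm}\label{thm-charge}
Let $M=M(q)=P\ovt Q$, where $P$ and $Q$ are diffuse infinite factors. If $P\lessdot M_S$ and $Q\lessdot M_{S^c}$, then $q_S=0$.
\end{thm}

\begin{proof}
Put $\widehat M=M\ovt M=M(q\sqcup q)$, with the same wiring on both copies. The flows attached to the indices of the first copy are the $\alpha^j\otimes\id$. We identify $M$ with $M\otimes1$ and extend automorphisms of $M$ by the identity on the second copy.

Whatever the value of $q_S$, the set formed by $S^c$ in the first copy and $S$ in the second copy has sum zero. So Proposition \ref{prop-structure} gives a decomposition $\widehat M=C\ovt D$ into type III factors such that
\begin{itemize}
\item $M_{S^c}\subset C$, and $\alpha^j$ fixes $C$ pointwise for $j\in S$;
\item $M_S\subset D$, and $\alpha^j$ fixes $D$ pointwise for $j\notin S$.
\end{itemize}

\begin{claim}
There is $u\in\mathcal U(\widehat M)$ such that $uQu^*\subset C$ and $uPu^*\subset D$.
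\end{claim}

Indeed, $\langle\widehat M,C\rangle\subset\langle M,M_{S^c}\rangle\ovt\B(\rL^2(M))$, so $Q\lessdot C$ inside $\widehat M$. Likewise, $P\lessdot D$. By Proposition \ref{prop-full} and Lemma \ref{lem-tf}, there are unitaries $u_1,u_2$ with $u_1Qu_1^*\subset C$ and $u_2Pu_2^*\subset D$. Write $\widehat M=Y\ovt u_1Qu_1^*$, so that $D\subset Y$. The embeddings $\Ad(u_1)$ and $\Ad(u_2)$ of $P$ take values in $Y$ and are intertwined by $u_2u_1^*$. Their relative commutants in $\widehat M$, and hence in $Y$, are factors. The first relative commutant in $Y$ is isomorphic to $M$. By Lemma \ref{lem-conj}, the two embeddings are conjugate by some $u_3\in\mathcal U(Y)$. Then $u=u_3u_1$ proves the Claim.

Fix $t\in\R$ and a faithful normal product state $\mu=\mu_P\otimes\mu_Q$ on $M$. Put
$$\beta=\prod_{j\notin S}\alpha_t^j,\qquad\gamma=\prod_{j\in S}\alpha_t^j,\qquad\tau_P=\sigma_t^{\mu_P}\otimes\id_Q,\qquad\tau_Q=\id_P\otimes\sigma_t^{\mu_Q}.$$
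Since $\beta$ fixes $uPu^*$ pointwise, $\beta(u)^*u$ intertwines $\id_P$ and $\beta|_P$. By Lemma \ref{lem-conj}, modulo an inner automorphism of $M$, $\beta$ has the form $\id_P\otimes\beta_0$. In the same way, $\gamma$ has the form $\gamma_0\otimes\id_Q$.

Now $\beta\gamma=\sigma_t^{\widehat\psi}$ equals $\tau_P\tau_Q$ modulo an inner automorphism, and a tensor product of two automorphisms is inner only if both are. So there are $a,b\in\mathcal U(M)$ such that
$$\beta=\Ad(a)\tau_Q\qquad\text{and}\qquad\gamma=\Ad(b)\tau_P.$$

As $\beta$ and $\gamma$ commute, $\beta(b)a$ and $\gamma(a)b$ differ by a scalar. The main point is that this scalar is $1$. Put $v=\beta(u)au^*$ and $w=\gamma(u)bu^*$. On $\widehat M$, we have
$$\beta=\Ad(v)\circ\big(\Ad(u)\,\tau_Q\Ad(u^*)\big).$$
Both $\beta$ and $\Ad(u)\tau_Q\Ad(u^*)$ fix $D$ pointwise, the latter because $D$ commutes with $uQu^*$. So $v\in D'\cap\widehat M=C$. Likewise, $w\in D$. Thus $\gamma(v)=v$, $\beta(w)=w$ and $vw=wv$. We get
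$$\beta\gamma(u)\,\beta(b)a=\beta(wu)a=wvu=vwu=\gamma(vu)b=\beta\gamma(u)\,\gamma(a)b.$$
So we may put $d=\beta(b)a=\gamma(a)b$. This gives
\begin{equation}\label{eq-d}
\gamma(d)\,b=\beta\gamma(b)\,d.
\end{equation}

We have $\sigma_t^{\widehat\psi}=\beta\gamma=\Ad(d)\sigma_t^\mu$, so $[D\widehat\psi:D\mu]_t=\zeta d$ for some scalar $\zeta$. Moreover, $\mu\circ\gamma^{-1}=\mu(b^*\cdot b)$, so that
$$[D(\mu\circ\gamma^{-1}):D\mu]_t=b\,\sigma_t^\mu(b^*)=b\,d^*\,\beta\gamma(b)^*\,d.$$
By the chain rule and \eqref{eq-d},
$$[D(\widehat\psi\circ\gamma^{-1}):D\mu]_t=\zeta\,\gamma(d)\,b\,d^*\,\beta\gamma(b)^*\,d=\zeta d=[D\widehat\psi:D\mu]_t.$$
On the other hand, $\widehat\psi\circ\gamma^{-1}=e^{-\kappa q_St}\widehat\psi$ by Proposition \ref{prop-structure}. Hence $e^{\ri\kappa q_St^2}=1$. Since $t$ is arbitrary and $\kappa\neq0$, we conclude that $q_S=0$.
\end{proof}

\subsection*{Proofs of the main results}

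\begin{proof}[Proof of Theorem \ref{thmA}]
(1) Write $M=M_1\ovt\cdots\ovt M_m\ovt L=M_1\ovt Y$ and let $M=P\ovt Q$. We first show that $P\preceq Y$ or $Q\preceq Y$.

Embed $M_1$ with expectation into an algebra $\cM_1$ satisfying Definition \ref{def-rao} with data $B,A,\cC$. Apply Lemma \ref{lem-average} to $P\subset\cM=\cM_1\ovt Y$, with $n=1$ and $B_1=B\ovt Y$. If $S=\emptyset$, then $P\lessdot Y$ inside $\cM$, by \eqref{eq-map} and \eqref{eq-amen}. If $S=\{1\}$, then $Q\lessdot Y$ inside $\cM$, by Proposition \ref{prop-ao} applied to $(A\otimes1,\cC\otimes1)$.

The left $M_1$-modules $\rL^2(M_1)\otimes\ell^2$ and $\rL^2(\cM_1)\otimes\ell^2$ are isomorphic. So there is a normal ucp map $\B(\rL^2(M_1))\to\B(\rL^2(\cM_1))$ that is the identity on $M_1$. Tensoring it with $\id_Y$, we see that $P\lessdot Y$ or $Q\lessdot Y$ inside $M$. By Lemma \ref{lem-tf}(2) and (3), we get $P\preceq Y$ or $Q\preceq Y$.

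By Lemma \ref{lem-tf}(1), one of $P,Q$ is stably unitarily conjugate to a tensor factor of $Y$. By induction on $m$, it has the stated form, and then so does its relative commutant. The subset is unique because $M_i\npreceq M_i^c$. Indeed, a normal conditional expectation from $\B(\rL^2(M_i))$ onto $M_i$ would force $M_i$ to be of type I.

(2) Only one implication needs a proof. After tensoring $M_0$ and $N_0$ with $\B(\ell^2)$, we may assume that $M_0\ovt P=N_0\ovt Q$, where $P=M_1\ovt\cdots\ovt M_m$ and $Q=N_1\ovt\cdots\ovt N_n$ are full. By \eqref{eq-amen}, we have $P\lessdot Q$ and $Q\lessdot P$. Lemma \ref{lem-tf} gives $P\sim Q$ and $M_0\sim N_0$.

By (1), applied with $L=\B(\ell^2)$, the prime factor $N_1$ is stably unitarily conjugate to a single $M_i$ inside $P\ovt L\cong Q\ovt L$. We pass to relative commutants and conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
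By Propositions \ref{prop-structure} and \ref{prop-full}, it only remains to show that $S\mapsto P_S$ induces the bijection in (2).

Let $M=P\ovt Q$. If $P$ or $Q$ is of type I, then $P\sim\C$ or $P\sim M$. Otherwise both are diffuse. One of them is of type III, so after moving a type ${\rm I}_\infty$ factor from it to the other, we may assume that both are infinite. Theorems \ref{thm-location} and \ref{thm-charge} give a subset $S$ with $q_S=0$, $P\lessdot M_S\subset P_S$ and $Q\lessdot M_{S^c}\subset P_{S^c}$. By Lemma \ref{lem-tf}, we have $P\preceq P_S$ and $Q\preceq P_{S^c}$, and hence $P\sim P_S$.

Suppose that $P_S\preceq P_T$ and that there is $j\in S\setminus T$. Since $P_T\subset B_j$, we have $\ell^\infty(\Gamma_j)\subset\langle M,P_T\rangle$. Compose a conditional expectation $\langle M,P_T\rangle\to P_S$ with $\rE_B$. This gives a $\Gamma_j$-equivariant ucp map from $\ell^\infty(\Gamma_j)$ into the center of $B\cap P_S$, which is $\C$. So $\Gamma_j$ is amenable, a contradiction. Therefore $P_S\sim P_T$ implies $S=T$.
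\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Theorem \ref{thmB} and induction on $r$, the factor $M(q)$ is a tensor product of $r$ prime factors if and only if $q$ can be partitioned into $r$ minimal zero-sum sequences.

Kainrath \cite{Ka99} proved that in a Krull monoid with infinite class group and a prime divisor in each class, every nonempty finite subset of $\{2,3,\dots\}$ is the set of lengths of the factorizations of some element into irreducibles. This applies to the monoid of unordered finite sequences of integers with sum zero \cite[Section 2.5]{GH06}. So some such sequence has set of lengths $\mathcal L$.

If this sequence contains zeros, replace them one at a time by a pair $(t,-t)$, where $t$ exceeds the sum of the absolute values of all the other terms. Like the zero it replaces, this pair is a block of every partition into minimal sequences with sum zero. So the set of lengths does not change. For the resulting sequence $q$, the factor $M(q)$ has the required property.
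\end{proof}

\end{document}
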